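\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\arr}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}

\title[Global shadowing and infra-nilmanifolds]{Global shadowing, locally connected Smale spaces, and infra-nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a homeomorphism of a connected and locally connected compact metric space, and let $F$ be its lift to a Galois covering. We show that $f$ is topologically conjugate to a hyperbolic infra-nilmanifold automorphism if every pseudo-orbit of $F$ with bounded jumps stays at bounded distance from exactly one orbit. Nothing is assumed about the group of deck transformations. We also strengthen a theorem of V.~Nekrashevych on Smale spaces with a virtually nilpotent splitting: instead of a splitting, it is enough to assume that no two orbits of $F$ stay at bounded distance from each other.
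\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An \emph{infra-nilmanifold} is a quotient $\Gamma\backslash L$ of a simply connected nilpotent Lie group $L$ by a group $\Gamma<L\rtimes\Aut(L)$ that acts freely, properly and co-compactly, and in which $\Gamma\cap L$ has finite index. If an automorphism of $L$ normalizes $\Gamma$ and its differential has no eigenvalues on the unit circle, then it induces a \emph{hyperbolic infra-nilmanifold automorphism}. Up to topological conjugacy, these maps are the only known Anosov diffeomorphisms. They are also the only known Smale spaces that are connected and locally connected. (A \emph{Smale space} is a compact metric space with an expansive homeomorphism that has the pseudo-orbit tracing property; see~\cite{ombach} for the equivalence with the definition by local product structures.)

The theorems that recognize these examples usually need two things: a global product structure on a covering, and information about the group of deck transformations. J.~Franks~\cite{franks} and A.~Manning~\cite{manning} assume that the underlying manifold is an infra-nilmanifold, and so does N.~Sumi~\cite{sumi} for homeomorphisms. M.~Brin and A.~Manning~\cite{brinmanning} use a pinching condition that forces polynomial growth of the fundamental group. A.~Hammerlindl~\cite{hammerlindl} derives polynomial growth from a polynomial bound on the global product structure.

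For Smale spaces the corresponding result is due to V.~Nekrashevych. A \emph{splitting} of a Smale space $(\X, f)$ is a covering $\pi:A\times B\arr\X$ that respects the local product structures and maps the sets $A\times\{b\}$ and $\{a\}\times B$ homeomorphically onto stable and unstable leaves, taken with their intrinsic topology.

\begin{theorem}[{\cite[Theorem~1.4]{nek}}]
\label{th:nek}
A connected and locally connected Smale space that has a splitting with a virtually nilpotent group of deck transformations is topologically conjugate to a hyperbolic infra-nilmanifold automorphism.
\end{theorem}

The parallel theorem for expanding maps needs no hypothesis on the group, see~\cite{gromov} and~\cite[Theorem~1.2]{nek}. There the lift expands a metric, which gives polynomial growth by a volume count. That count is not available for hyperbolic maps. Our aim is to prove a hyperbolic theorem that is nevertheless free of assumptions on the group, and of growth estimates of any kind.

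The following notation is fixed for the whole paper. The space $\X$ is compact, metrizable, connected and locally connected, and $f:\X\arr\X$ is a homeomorphism. The map $\pi:\M\arr\X$ is a connected Galois covering with group of deck transformations $G$, and $F:\M\arr\M$ is a homeomorphism such that $\pi\circ F=f\circ\pi$. We measure distances in $\M$ with a proper $G$-invariant metric $d$.

\begin{defi}
A sequence $(x_n)_{n\in\Z}$ in $\M$ is a \emph{$k$-pseudo-orbit} if $d(Fx_n, x_{n+1})\le k$ for all $n$. It is a \emph{pseudo-orbit} if this holds for some $k$, however large. Two sequences $(x_n)$ and $(y_n)$ are \emph{parallel} if $\sup_n d(x_n, y_n)<\infty$.

The lift $F$ is \emph{globally expansive} if the orbits of distinct points are never parallel. It has \emph{global shadowing} if every pseudo-orbit is parallel to an orbit.
\end{defi}

These notions go back to the work of Franks on $\pi_1$-diffeomorphisms~\cite{franks}; see also~\cite{handel,gromov:horseshoe}. Our main result is the following.

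\begin{theorem}
\label{th:main}
The following conditions are equivalent.
\begin{enumerate}
\item The lift $F$ is globally expansive and has global shadowing.
\item The lift $F$ is globally expansive, $(\X, f)$ is a Smale space, and $G$ is virtually nilpotent.
\item The system $(\X, f)$ is topologically conjugate to a hyperbolic infra-nilmanifold automorphism, and $\pi$ is the universal covering.
\end{enumerate}
\end{theorem}

Let us compare this with Theorem~\ref{th:nek}. A covering of a Smale space is a splitting if and only if $F$ is globally expansive and every pseudo-orbit \emph{with a single jump} is parallel to an orbit (Proposition~\ref{pr:splitting}). Thus Theorem~\ref{th:nek} has three hypotheses on the covering: global expansivity, shadowing of single jumps, and virtual nilpotency. The implication (2)$\Rightarrow$(3) removes the second of them, so it contains Theorem~\ref{th:nek}. The implication (1)$\Rightarrow$(3) removes the third, once all pseudo-orbits are shadowed. It applies to arbitrary homeomorphisms; to our knowledge it is new even for Anosov diffeomorphisms. Theorem~\ref{th:nek} itself is used in the last step of the proof.

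Neither half of condition (1) suffices alone. The trivial covering always has global shadowing. The lift of a pseudo-Anosov map to the universal covering is globally expansive.

The main step is a theorem about groups. Let $\phi$ be an automorphism of a group $G$. For a finite set $T\subset G$ put
\[P_m(\phi, T)=T\phi(T)\cdots\phi^{m-1}(T),\qquad h(\phi)=\sup_T\limsup_{m\to\infty}\frac1m\log|P_m(\phi, T)|.\]
The number $h(\phi)$ is the \emph{algebraic entropy} of $\phi$, see~\cite{dgb}. We call a subgroup $H$ \emph{invariant} if $\phi(H)=H$. If $H$ is invariant and has a finite generating set $S$, with word length $|\cdot|$, we put
\[\lambda(\phi, H)=\lim_{n\to\infty}\Bigl(\max_{s\in S}|\phi^n(s)|\Bigr)^{1/n},\qquad
\lambda^*(H)=\max\{\lambda(\phi, H), \lambda(\phi^{-1}, H)\}.\]
The limit exists by submultiplicativity and does not depend on $S$.

\begin{theorem}
\label{th:group}
Let $\phi$ be an automorphism of a finitely generated group $G$. Suppose that $h(\phi)<\infty$, and that there is $\kappa>1$ such that $\lambda^*(H)\ge\kappa$ for every infinite finitely generated invariant subgroup $H$. Then $G$ is virtually nilpotent.
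\end{theorem}

The proof follows the plan of Gromov's proof of the polynomial growth theorem~\cite{gromov}: a limit space, Hilbert's fifth problem, the Tits alternative, and an induction on kernels. Finite entropy takes the place of polynomial growth at each of these stages.

The statement that one would most like to have is that \emph{every} connected and locally connected Smale space with a splitting is conjugate to a hyperbolic infra-nilmanifold automorphism. We do not prove it. By Theorem~\ref{th:main} and uniqueness of splittings, it is equivalent to a positive answer to the next question, which does not mention the group.

\begin{question}
Let $\pi$ be a splitting, so that pseudo-orbits with one jump are parallel to orbits. Is every pseudo-orbit parallel to an orbit?
\end{question}

\subsection*{Structure of the paper}
Section~\ref{s:lifts} contains two elementary lemmas on globally expansive lifts. Section~\ref{s:entropy} is purely algebraic, and proves Theorem~\ref{th:group}. In Section~\ref{s:shadowing} we verify its hypotheses for a lift that is globally expansive and has global shadowing; this gives (1)$\Rightarrow$(2). In Section~\ref{s:nilpotent} we construct a splitting from condition (2) and finish the proof of Theorem~\ref{th:main}.

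\section{Globally expansive lifts}
\label{s:lifts}

By the Bing--Moise theorem~\cite{bing}, the topology of $\X$ is given by a geodesic metric. We take for $d$ the lift of this metric to $\M$. Then $\M$ is a proper geodesic space, $\pi$ is a local isometry, and $G$ acts on $\M$ freely, properly and co-compactly by isometries. Hence $G$ is finitely generated, and its orbit maps are quasi-isometries. Any other proper $G$-invariant metric defines the same pseudo-orbits and the same relation of being parallel.

We denote by $\phi$ the automorphism $g\mapsto FgF^{-1}$ of $G$, so that
\[F^ng=\phi^n(g)F^n.\]
By co-compactness, $F$ and $F^{-1}$ are uniformly continuous. If $(x_n)$ is a $k$-pseudo-orbit, then so is its \emph{translate} $(\phi^n(g)x_n)$.

Global expansivity and global shadowing do not depend on the choice of the lift. Indeed, another lift has the form $gF$. Writing $(gF)^n=\gamma_nF^n$ with $\gamma_n\in G$, we see that $(x_n)\mapsto(\gamma_nx_n)$ takes $k$-pseudo-orbits of $F$ to $k$-pseudo-orbits of $gF$, for every $k\ge 0$.

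We say that $x, y\in\M$ are \emph{$K$-close on} a set $I\subset\Z$ if $d(F^nx, F^ny)\le K$ for all $n\in I$.

\begin{lemma}
\label{lem:nu}
Let $F$ be globally expansive. For all $K, \epsilon>0$ there is an integer $\nu=\nu(K, \epsilon)\ge 1$ such that $d(x, y)\le\epsilon$ whenever $x$ and $y$ are $K$-close on $[-\nu, \nu]$.
\end{lemma}

\begin{proof}
Otherwise there are pairs $x_i, y_i$ that are $K$-close on $[-i, i]$, with $d(x_i, y_i)>\epsilon$. After applying elements of $G$ and passing to a subsequence, they converge to two distinct points with parallel orbits.
\end{proof}

The next lemma is the standard doubling argument, compare~\cite{fried} and~\cite[Proposition~3.1]{nek}.

\begin{lemma}
\label{lem:chain}
Let $F$ be globally expansive, let $\epsilon>0$, and put $\Delta=\nu(2\epsilon, \epsilon)$. Let $x_0, \ldots, x_N$ be points of $\M$, where $N\le 2^q$. If consecutive points are $\epsilon$-close on $[a, b]$, then $x_0$ and $x_N$ are $\epsilon$-close on $[a+q\Delta, b-q\Delta]$. Here $a$ or $b$ may be infinite.
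\end{lemma}

\begin{proof}
The points $x_i$ and $x_{i+2}$ are $2\epsilon$-close on $[a, b]$, hence $\epsilon$-close on $[a+\Delta, b-\Delta]$. Delete every second point and use induction on $q$.
\end{proof}

\section{Automorphisms of finite entropy}
\label{s:entropy}

In this section $G$ is an abstract group with an automorphism $\phi$. Generating sets are finite and symmetric. The standard facts on nilpotent groups that we use can be found in~\cite{dk}.

\subsection{First properties}
Entropy does not increase when we pass to an invariant subgroup or to a quotient by an invariant normal subgroup. The number $\lambda$ does not increase when we pass to such a quotient. We also have
\begin{equation}
\label{eq:formal}
h(\phi^{-1})=h(\phi),\qquad h(\phi^k)\le kh(\phi)\quad(k\ge 1),\qquad h(\Ad(a)\circ\phi)=h(\phi),
\end{equation}
where $\Ad(a)(g)=aga^{-1}$. The first relation follows from
\begin{equation}
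\label{eq:reverse}
\phi^{m-1}(T)\cdots\phi(T)T=P_m(\phi, T^{-1})^{-1}=\phi^{m-1}\bigl(P_m(\phi^{-1}, T)\bigr).
\end{equation}
The second follows from $P_m(\phi^k, T)\subset P_{km}(\phi, T\cup\{1\})$. The third follows from $P_m(\phi, Ta)=P_m(\Ad(a)\circ\phi, T)\cdot a\phi(a)\cdots\phi^{m-1}(a)$.

\begin{lemma}
\label{lem:amenable}
If $h(\phi)<\infty$, then $G$ is amenable.
\end{lemma}

\begin{proof}
Let $S\ni 1$ be a finite set, let $k\ge 1$, and put $K=2e^{h(\phi)}$. There is $m$ such that $|P_{m+1}(\phi, S^k)|\le K|P_m(\phi, S^k)|$. For $E=\phi(P_m(\phi, S^k))$ this says that $|S^kE|\le K|E|$. So one of the sets $E'=S^jE$, $0\le j<k$, satisfies $|SE'|\le K^{1/k}|E'|$. Since $K$ does not depend on $k$, F{\o}lner's criterion applies.
\end{proof}

A finitely generated virtually nilpotent group $Q$ has a characteristic torsion-free nilpotent subgroup $Q_0$ of finite index. An automorphism $\phi$ of $Q$ induces an automorphism of the Malcev completion $L$ of $Q_0$. We call the eigenvalues of its differential the \emph{eigenvalues of $\phi$ on $Q$}. They do not depend on $Q_0$. If $Q'$ is an invariant normal subgroup, then the list of eigenvalues on $Q$ is the union of the lists for $Q'$ and for $Q/Q'$.

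\begin{lemma}
\label{lem:eigen}
Let $\mu_1, \ldots, \mu_d$ be the eigenvalues of $\phi$ on an infinite finitely generated virtually nilpotent group $Q$. Then
\[\lambda(\phi, Q)\le\max_i|\mu_i|,\qquad h(\phi)\ge\sum_{|\mu_i|>1}\log|\mu_i|=\frac12\sum_i\bigl|\log|\mu_i|\bigr|.\]
\end{lemma}

\begin{proof}
Since $\phi$ preserves a lattice in $L$, we have $\prod|\mu_i|=1$. This gives the equality, and shows that $\max|\mu_i|\ge 1$.

The map $\phi^n$ is $\|D\phi^n\|$-Lipschitz for a left-invariant Riemannian metric on $L$, and this metric is quasi-isometric to the word metric of $Q_0$. Hence the first inequality holds for $Q_0$. If $C$ is a finite set with $Q=Q_0C$, then $\phi(C)\subset RC$ for a finite set $R\subset Q_0$. So $\phi^n(C)\subset\phi^{n-1}(R)\cdots RC$, and the inequality holds for $Q$.

Now let $C\subset L$ be a compact neighborhood of $1$ with $Q_0C=L$. Choose a finite set $T\subset Q_0$ with $\phi(C)\subset TC$. Then $\phi^m(C)\subset\phi^{m-1}(T)\cdots TC$. Let $L^u$ be the closed connected subgroup corresponding to the eigenvalues with $|\mu_i|>1$, equipped with its Haar measure. The measures of the sets $qC\cap L^u$, $q\in Q_0$, are bounded by the measure of $C^{-1}C\cap L^u$. The measure of $\phi^m(C)\cap L^u$ is a positive constant times $\prod_{|\mu_i|>1}|\mu_i|^m$. Together with~\eqref{eq:reverse}, this gives the bound on entropy.
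\end{proof}

\subsection{The commutator subgroup}
Let $S$ be a generating set of $G$, and consider the Cayley graph with edges $\{g, gs\}$, $s\in S$. For a non-zero homomorphism $\chi:G\arr\R$, let $\|\chi\|=\max_{s\in S}\chi(s)$. Denote by $\Gamma_\chi(a)$ the subgraph spanned by the vertices $g$ with $\chi(g)\ge a$. Let $\Sigma$ be the set of those $\chi$ for which $\Gamma_\chi(0)$ is connected.

We use two results of R.~Bieri, W.~Neumann and R.~Strebel~\cite{bns}; see~\cite{strebel} for this form of the definition. The set $\Sigma$ does not depend on $S$, and so it is invariant under automorphisms of $G$. The group $[G, G]$ is finitely generated if and only if $\Sigma$ contains every non-zero $\chi$.

\begin{proposition}
\label{pr:commutator}
If $G$ is finitely generated and $h(\phi)<\infty$, then $[G, G]$ is finitely generated.
\end{proposition}

\begin{proof}
Suppose that a non-zero $\chi$ is not in $\Sigma$. Choose $t\in S$ with $\chi(t)=\|\chi\|$. We claim that for some $s\in S$ with $\chi(s)\ge 0$ the vertex $t^{-1}st$ is not connected to $1$ in $\Gamma_\chi(0)$. This is the usual criterion for $\Sigma$, and we recall its proof. If the claim fails, then for every edge $\{g, g'\}$ of $\Gamma_\chi(a)$ the vertices $gt$ and $g't$ are connected in $\Gamma_\chi(a+\|\chi\|)$. Hence a path in $\Gamma_\chi(a)$ from $1$ to a vertex $g$ with $\chi(g)\ge 0$ can be replaced by a path $1, t, \ldots, gt, g$ in $\Gamma_\chi(\min\{0, a+\|\chi\|\})$. Repeating this, we find that $\Gamma_\chi(0)$ is connected, which is false.

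Fix $n\ge 1$, and put $u_i=t^{-i}st^i$ for $1\le i\le n$. Then $\chi(u_i)\ge 0$, and $u_i$ is connected to $1$ in $\Gamma_\chi(-i\|\chi\|)$. It is not connected to $1$ in $\Gamma_\chi(-(i-1)\|\chi\|)$. Otherwise $t^{1-i}$ and $u_it^{1-i}$ would be connected in that graph, and left multiplication by $t^{i-1}$ would contradict the choice of $s$. Consequently, $u_1, \ldots, u_n$ lie in different components of $\Gamma_\chi(0)$, and all of them are connected to $1$ in $\Gamma_\chi(-n\|\chi\|)$.

None of the homomorphisms $\chi_j=\chi\circ\phi^j$ belongs to $\Sigma$. Let $t_j$ and $u_{i, j}$ be the elements constructed above for $\chi_j$. Put
\[\ell=\max_{s\in S}|\phi(s)|,\qquad k=(n+1)\ell,\qquad v_{i, j}=u_{i, j}t_j^k.\]
All the $v_{i, j}$ belong to the ball $T$ of radius $2n+1+k$. Given $i_0, \ldots, i_{m-1}\in\{1, \ldots, n\}$, define
\[y_m=1,\qquad y_j=v_{i_j, j}\,\phi(y_{j+1})\quad(0\le j<m).\]
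Then $y_0\in P_m(\phi, T)$.

We show by descending induction that, for $j<m$, the vertex $y_j$ lies in the component of $u_{i_j, j}$ in $\Gamma_{\chi_j}(0)$. By the inductive hypothesis, or because $y_m=1$, the vertex $y_{j+1}$ is connected to $1$ in $\Gamma_{\chi_{j+1}}(-n\|\chi_{j+1}\|)$. Apply $\phi$ to such a path, and join consecutive vertices by paths of length at most $\ell$. Since $\|\chi_{j+1}\|\le\ell\|\chi_j\|$, we get a path from $1$ to $\phi(y_{j+1})$ in $\Gamma_{\chi_j}(-k\|\chi_j\|)$. As $\chi_j(v_{i_j, j})\ge k\|\chi_j\|$, its translate connects $v_{i_j, j}$ to $y_j$ in $\Gamma_{\chi_j}(0)$. The vertices $u_{i_j, j}$ and $v_{i_j, j}$ are connected in $\Gamma_{\chi_j}(0)$ too, which completes the induction.

It follows that $y_0$ determines $i_0$, hence $y_1$, hence $i_1$, and so on. So $|P_m(\phi, T)|\ge n^m$ and $h(\phi)\ge\log n$. Since $n$ is arbitrary, this is a contradiction.
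\end{proof}

\subsection{Virtually polycyclic groups}

\begin{proposition}
\label{pr:polycyclic}
Suppose that $h(\phi)<\infty$, and that $G$ has a finite series of invariant normal subgroups in which every factor is finite or free abelian of finite rank. Then $G$ is virtually nilpotent.
\end{proposition}

\begin{proof}
We use a trace argument in the manner of Burnside. Let $V\cong\Z^d$ be one of the factors. Let $\rho(a)$ and $A$ be the matrices by which $\Ad(a)$ and $\phi$ act on $V$. By~\eqref{eq:formal} and Lemma~\ref{lem:eigen}, the eigenvalues of $\rho(a)A^j$ have absolute value at most $e^{jh(\phi)}$, for all $a\in G$ and $j\ge 1$. So each of the functions $a\mapsto\tr(\rho(a)A^j)$ is bounded. By the Cayley--Hamilton theorem, the identity matrix is a linear combination of $A, \ldots, A^d$. Hence $\tr\rho(a)$ is bounded on $G$. Applying this to the powers of $a$, we see that all eigenvalues of $\rho(a)$ have absolute value at most $1$.

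If $\rho(a)$ is congruent to the identity modulo $2d+1$, then $\tr\rho(a)=d$, and so $\rho(a)$ is unipotent. Therefore, a subgroup $G_0$ of finite index acts unipotently on all free abelian factors and trivially on all finite factors. By Kolchin's theorem, the series has a refinement on whose factors $G_0$ acts trivially. Its intersection with $G_0$ is a central series of $G_0$.
\end{proof}

\subsection{The limit space}
We need the following form of the theorem of D.~Montgomery and L.~Zippin~\cite{mz}, as it is used in~\cite{gromov}. If a proper metric space is connected, locally connected and finite-dimensional, and its isometry group is transitive, then this group is a Lie group with finitely many components.

\begin{proposition}
\label{pr:quotient}
Let $G$ be finitely generated. Suppose that $h=h(\phi)<\infty$ and $\lambda=\lambda(\phi, G)>1$. Then there is an invariant normal subgroup $N$ such that $G/N$ is virtually solvable and $\lambda(\phi, G/N)\ge\lambda$.
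\end{proposition}

\begin{proof}
Let $\Lambda_n=\max_{s\in S}|\phi^n(s)|$. By submultiplicativity, $\Lambda_n\ge\lambda^n$. So $Z(\tau)=\sum_{n\ge 0}\tau^n\Lambda_n$ is finite for $0<\tau<1/\lambda$ and tends to infinity as $\tau\uparrow 1/\lambda$. As in Patterson's construction~\cite{patterson}, choose a sequence $\tau_i\uparrow 1/\lambda$ such that the limit
\[\|g\|=\lim_{i\to\infty}\frac1{Z(\tau_i)}\sum_{n\ge 0}\tau_i^n|\phi^n(g)|\]
exists for every $g\in G$. The function $\|\cdot\|$ is symmetric and subadditive, and
\[\|g\|\le|g|,\qquad\sum_{s\in S}\|s\|\ge 1,\qquad\|\phi(g)\|=\lambda\|g\|.\]

Let $Y$ be the complete metric space obtained from the pseudo-metric $\|g^{-1}g'\|$ on $G$, and let $y_0\in Y$ be the image of $1$. The group $G$ acts on $Y$ by isometries, and the orbit of $y_0$ is dense. The automorphism $\phi$ induces a similarity of $Y$ with ratio $\lambda$ that fixes $y_0$. Put $B=\{g\in G:\|g\|\le 1\}$. The closure of $By_0$ contains the open unit ball around $y_0$.

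\emph{The space $Y$ is proper and finite-dimensional.} Let $\lambda^k\ge 2$, and let $T\subset B$ be a finite set whose elements are at pairwise distances greater than $4\lambda^{-k}$. A product $t_0\phi^{-k}(t_1)\cdots\phi^{-(m-1)k}(t_{m-1})$ with $t_i\in T$ lies within distance $\sum_{j\ge 1}\lambda^{-jk}\le 2\lambda^{-k}$ of $t_0$. Hence it determines $t_0$, and by induction all the $t_i$. So $|P_m(\phi^{-k}, T)|=|T|^m$, and $|T|\le e^{kh}$ by~\eqref{eq:formal}. Thus $B$ is covered by at most $e^{kh}$ balls of radius $4\lambda^{-k}$. Using the similarity, we conclude that closed balls of $Y$ are compact and that the Hausdorff dimension of $Y$ is at most $h/\log\lambda$. In particular, its topological dimension is finite.

Since $Y$ is proper and $Gy_0$ is dense, the isometry group of $Y$ is transitive by the Arzel\`a--Ascoli theorem.

\emph{The space $Y$ is connected and locally connected.} Since $B$ is totally bounded, $B\subset T\phi^{-1}(B)$ for a finite set $T$. Since $S\subset B$, we have $\phi(T)\subset B^r$ for some $r$. Therefore $B\subset\phi^{-1}(B)^{r+1}$. Iterating this inclusion, we connect $y_0$ to any point of $By_0$ by a chain with steps of size at most $\lambda^{-m}$, for every $m$. All these chains stay in the closed ball of radius $D=(r+1)\sum_{j\ge 1}\lambda^{-j}$ around $y_0$. This ball is compact, so the component of $y_0$ in it contains the open unit ball. Applying powers of the similarity, we see that $Y$ is connected and that $y_0$ has arbitrarily small connected neighborhoods. By transitivity, the same holds for every point.

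Hence the isometry group $I$ of $Y$ is a Lie group with finitely many components. Let $N$ be the kernel of the action of $G$ on $Y$; it is invariant. The group $G/N<I$ is finitely generated, and it is amenable by Lemma~\ref{lem:amenable}. The adjoint representation of the identity component of $I$ has central kernel, so $G/N$ is virtually solvable by the Tits alternative~\cite{tits}. Finally, $\|\cdot\|$ descends to $G/N$ and is bounded there by the word length. Since $\|\phi^n(s)\|=\lambda^n\|s\|$ and $\|s\|>0$ for some $s\in S$, we get $\lambda(\phi, G/N)\ge\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:group}}
We construct finitely generated characteristic subgroups $G=G_0>G_1>\cdots$, continuing as long as $G_i$ is infinite.

Suppose that $G_i$ is infinite. Proposition~\ref{pr:quotient}, applied to $\phi$ or to $\phi^{-1}$, gives an invariant normal subgroup $N$ of $G_i$ such that $G_i/N$ is virtually solvable and $\lambda^*(G_i/N)\ge\kappa$. Choose a characteristic subgroup $K$ of finite index in $G_i$ whose image in $G_i/N$ is solvable. Let $G_{i+1}$ be a term of the derived series of $K$ that is contained in $N$. Then $\lambda^*(G_i/G_{i+1})\ge\kappa$.

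By Proposition~\ref{pr:commutator}, all terms of the derived series of $K$ are finitely generated. In particular, so is $G_{i+1}$. Inserting the preimages of the torsion subgroups of the factors, we connect $G_i$ to $G_{i+1}$ by a series of characteristic subgroups whose factors are finite or free abelian of finite rank.

Suppose that $G_d$ has been constructed. By Proposition~\ref{pr:polycyclic}, the group $G/G_d$ is virtually nilpotent. By Lemma~\ref{lem:eigen}, on each of the $d$ groups $G_i/G_{i+1}$ the automorphism $\phi$ has an eigenvalue $\mu$ with $\bigl|\log|\mu|\bigr|\ge\log\kappa$. The same lemma, applied to $G/G_d$, gives
\[h(\phi)\ge\frac d2\log\kappa.\]
So the construction stops, that is, some $G_d$ is finite. Proposition~\ref{pr:polycyclic} now applies to $G$ itself. \qed

\section{Global shadowing}
\label{s:shadowing}

We return to the notation of Section~\ref{s:lifts}. In this section $F$ is globally expansive and has global shadowing. Every pseudo-orbit is then parallel to the orbit of exactly one point, which we call its \emph{shadow}.

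Let $o$ be the shadow of a constant sequence. Then $Fo$ is also its shadow, so $Fo=o$. Hence $F(go)=\phi(g)o$ for all $g\in G$.

\subsection{Uniform shadowing}

\begin{lemma}
\label{lem:uniform}
For every $k$ there is $K$ such that every $k$-pseudo-orbit $(x_n)$ and its shadow $x$ satisfy $d(x_n, F^nx)\le K$ for all $n$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $i$ there is a $k$-pseudo-orbit that no orbit follows within distance $i$. Since $\M$ is proper, it has a finite segment that no orbit follows within distance $i$. This property is preserved by translates and by shifts of time. Every $G$-orbit comes within distance $\diam\X$ of every point, so we can concatenate translates of these segments with jumps of size at most $\diam\X$. Extend the result to negative times by an orbit. We get a pseudo-orbit that is parallel to no orbit, which is a contradiction.
\end{proof}

\begin{proposition}
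\label{pr:smale}
The system $(\X, f)$ is a Smale space.
\end{proposition}

\begin{proof}
Two orbits of $f$ that stay sufficiently close lift to parallel orbits of $F$, so $f$ is expansive.

Let $\eta>0$. Take $K$ from Lemma~\ref{lem:uniform} for $k=1$, and let $\nu=\nu(K+\eta, \eta)$. If $\delta\le 1$ is small enough, then every $\delta$-pseudo-orbit satisfies $d(F^jx_n, x_{n+j})\le\eta$ for $|j|\le\nu$. If $x$ is its shadow, then $x_n$ and $F^nx$ are $(K+\eta)$-close on $[-\nu, \nu]$, and so $d(x_n, F^nx)\le\eta$. Every $\delta$-pseudo-orbit of $f$ lifts to a $\delta$-pseudo-orbit of $F$. Hence $f$ has the pseudo-orbit tracing property.
\end{proof}

\subsection{Entropy}

\begin{proposition}
\label{pr:entropy}
We have $h(\phi)<\infty$.
\end{proposition}

\begin{proof}
Given $x\in\M$, choose $a_n\in G$ with $d(a_no, F^nx)\le\diam\X$. The distances $d(\phi(a_n)o, a_{n+1}o)$ are bounded by a constant independent of $x$ and $n$. So there is a finite set $T_0$, the same for all $x$, such that $a_{n+1}\in\phi(a_n)T_0$.

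Let $T\subset G$ be finite, and let $g=\phi^{m-1}(t_1)\cdots\phi(t_{m-1})t_m$ with $t_i\in T$. Put $t_n=1$ for $n>m$. Define $g_n=1$ for $n\le 0$ and $g_n=\phi(g_{n-1})t_n$ for $n\ge 1$, so that $g_m=g$. Then $(g_no)$ is a $k$-pseudo-orbit, where $k$ depends only on $T$. Let $(a_n)$ be the sequence chosen above for its shadow. By Lemma~\ref{lem:uniform}, we have $g_n\in a_nB$ for a finite symmetric set $B$ that depends only on $T$. In particular, $a_0\in B$, and
\[g\in\phi^m(B)\,\phi^{m-1}(T_0)\cdots\phi(T_0)T_0\,B.\]
So there are at most $|B|^2|T_0|^m$ such elements $g$. By~\eqref{eq:reverse}, $h(\phi)\le\log|T_0|$.
\end{proof}

\subsection{Growth on invariant subgroups}
The idea of the next proof is the following. If $\phi$ and $\phi^{-1}$ both grew slowly, then shadowing would connect $o$ to another point of its $G$-orbit by chains that are too short for Lemma~\ref{lem:chain}.

\begin{proposition}
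\label{pr:growth}
Let $\Delta=\nu(2, 1)$. Then $\lambda^*(H)\ge 2^{1/\Delta}$ for every non-trivial finitely generated invariant subgroup $H\le G$.
\end{proposition}

\begin{proof}
Let $S\ni 1$ be a finite symmetric generating set of $H$. If $\lambda^*(H)<2^{1/\Delta}$, then there are positive integers $k$ and $r$ such that
\[\phi^{\pm k}(S)\subset S^r,\qquad\Delta\log_2r<k.\]
For each letter $s\in S$ choose two words of length exactly $r$, representing $\phi^k(s)$ and $\phi^{-k}(s)$. This defines two substitutions on words.

Fix $s\in S$. Iterating the first substitution for $j>0$ and the second for $j<0$, we get words $w_j$, $j\in\Z$, of length $r^{|j|}$ that represent $\phi^{kj}(s)$. For $t\in[0, 1]$, let $g_j(t)$ be the element represented by the first $\lfloor tr^{|j|}\rfloor$ letters of $w_j$. Then
\[g_{j+1}(t)\in\phi^k(g_j(t))S^r\quad(j\ge 0),\qquad g_{j-1}(t)\in\phi^{-k}(g_j(t))S^r\quad(j\le 0).\]
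Hence $g_{j+1}(t)\in\phi^k(g_j(t))S^{r^2}$ for all $j\in\Z$. It follows that
\[\xi_{kj+i}(t)=F^i(g_j(t)o),\qquad j\in\Z,\quad 0\le i<k,\]
is a pseudo-orbit whose jumps are bounded independently of $t$. Let $x(t)$ be its shadow. Since $g_j(0)=1$ and $g_j(1)=\phi^{kj}(s)$, we have $x(0)=o$ and $x(1)=so$.

Suppose that $|t-t'|\le r^{-m}$. Then $g_j(t)^{-1}g_j(t')\in S$ for $|j|\le m$. By Lemma~\ref{lem:uniform}, the points $x(t)$ and $x(t')$ are $K$-close on $[-km, km]$, where $K$ does not depend on $m$, $t$ or $t'$. So they are $1$-close on $[-km+\nu, km-\nu]$, where $\nu=\nu(K, 1)$. Apply Lemma~\ref{lem:chain} to the points $x(ir^{-m})$, $0\le i\le r^m$. We get $d(F^no, F^n(so))\le 1$ whenever
\[|n|\le km-\nu-\Delta\lceil m\log_2r\rceil.\]
The right-hand side tends to infinity with $m$. So the orbits of $o$ and $so$ are parallel, whence $so=o$ and $s=1$. This holds for every $s\in S$, contrary to $H\ne\{1\}$.
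\end{proof}

Propositions~\ref{pr:entropy} and~\ref{pr:growth} are the hypotheses of Theorem~\ref{th:group}, so $G$ is virtually nilpotent. Together with Proposition~\ref{pr:smale}, this proves the implication (1)$\Rightarrow$(2) of Theorem~\ref{th:main}.

\section{Smale spaces with a virtually nilpotent covering}
\label{s:nilpotent}

\subsection{Leaves in the covering}
Let $(\X, f)$ be a Smale space, and suppose that $F$ is globally expansive. The \emph{stable leaf} $W_+(x)$ and the \emph{unstable leaf} $W_-(x)$ of $x\in\M$ consist of the points $y$ such that $d(F^nx, F^ny)\to 0$ as $n\to+\infty$ and as $n\to-\infty$, respectively. By global expansivity, \emph{a stable leaf and an unstable leaf have at most one common point}.

Fix $\epsilon>0$ so small that orbit segments of $f$ that stay within $\epsilon$ of each other lift to orbit segments of $F$ with the same property. Let $\Delta=\nu(2\epsilon, \epsilon)$. Define
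\[\sigma_\pm(x, y)=\inf\{n\in\Z\;:\;d(F^{\pm j}x, F^{\pm j}y)\le\epsilon\text{ for all }j\ge n\}.\]
By Lemma~\ref{lem:nu}, $\sigma_\pm(x, y)<+\infty$ if and only if $y\in W_\pm(x)$. The sets $\{y:\sigma_\pm(x, y)\le-n\}$ form a base of neighborhoods of $x$ for the intrinsic topology of $W_\pm(x)$. Lemma~\ref{lem:chain} gives
\begin{equation}
\label{eq:chain}
\sigma_\pm(x_0, x_N)\le\max_i\sigma_\pm(x_{i-1}, x_i)+\Delta\lceil\log_2N\rceil.
\end{equation}

The map $\pi$ is injective on each leaf, since non-trivial elements of $G$ move all points by a distance bounded away from zero. By the choice of $\epsilon$, it maps each leaf homeomorphically onto a leaf of $\X$, for the intrinsic topologies. The leaves of a locally connected Smale space are path connected~\cite[Theorem~4.1]{nek}, so the same is true in $\M$.

The local product structure of $\X$ gives $\delta>0$ such that
\begin{equation}
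\label{eq:local}
d(x, y)\le\delta\quad\Longrightarrow\quad\sigma_+(x, w)\le 0\text{ and }\sigma_-(y, w)\le 0\text{ for some }w\in\M.
\end{equation}
If moreover $y\in W_+(x)$, then $w=y$. Thus
\begin{equation}
\label{eq:oneplaque}
y\in W_+(x),\ d(x, y)\le\delta\quad\Longrightarrow\quad\sigma_+(x, y)\le 0,
\end{equation}
and similarly for unstable leaves.

\begin{lemma}
\label{lem:corner}
There is an integer $c>0$ with the following property. If $\sigma_+(x, y)\le a$ and $\sigma_-(x, z)\le b$ for integers $a, b$ with $a+b\le-c$, then there is a point $w\in W_-(y)\cap W_+(z)$, and
\[\sigma_+(z, w)\le a+c,\qquad\sigma_-(y, w)\le b+c.\]
\end{lemma}

\begin{proof}
Let $\nu=\nu(\epsilon, \delta/2)$ and $c=2\nu$. If $a+\nu\le j\le-b-\nu$, then $F^jy$ and $F^jz$ are within $\delta/2$ of $F^jx$. By~\eqref{eq:local}, there is a point $w$ with $\sigma_+(z, w)\le j$ and $\sigma_-(y, w)\le-j$. It is the only point of $W_-(y)\cap W_+(z)$, so it does not depend on $j$. Take the two extreme values of $j$.
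\end{proof}

In the next proposition global expansivity is not assumed in advance.

\begin{proposition}
\label{pr:splitting}
Let $(\X, f)$ be a Smale space. The covering $\pi$ is a splitting if and only if $F$ is globally expansive and every stable leaf in $\M$ meets every unstable leaf.
\end{proposition}

For a globally expansive lift, the last condition is equivalent to shadowing of pseudo-orbits with a single jump, since half-orbits that stay at bounded distance are asymptotic by Lemma~\ref{lem:nu}.

\begin{proof}
Let $\pi$ be a splitting. Then $F$ and $G$ preserve the direct product structure of $\M$, see~\cite[Section~5.1]{nek}, and its plaques are the leaves. So only global expansivity needs a proof. Suppose that $x$ and $y$ have parallel orbits, and let $w\in W_+(x)\cap W_-(y)$. Modulo $G$, the pairs $(F^nx, F^nw)$, $n\in\Z$, belong to a compact set $\mathcal K$ of pairs $(u, v)$ with $v\in W_+(u)$. Some power of $F$ moves a given pair of $\mathcal K$ into one plaque of a small open rectangle, and it does the same for all nearby pairs of $\mathcal K$. Hence $d(F^ju, F^jv)\to 0$ uniformly on $\mathcal K$ as $j\to+\infty$. Applying this to $(F^{-j}x, F^{-j}w)$, we get $x=w$. In the same way $y=w$.

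Conversely, denote by $[x, y]$ the point of $W_-(x)\cap W_+(y)$. Let us show that it depends continuously on $(x, y)$. Put $w=[x, y]$, and let $N$ be large. If $x'$ is close enough to $x$, then~\eqref{eq:local}, applied to $F^{-N}x$ and $F^{-N}x'$, gives $x''\in W_-(x')$ with $\sigma_+(x, x'')\le-N$. Lemma~\ref{lem:corner}, applied to $x, x'', w$, gives $\sigma_+(w, [x', y])\le c-N$. Similarly, $\sigma_-(w, [x, y'])\le c-N$ if $y'$ is close enough to $y$. One more application of the lemma gives $\sigma_-([x', y], [x', y'])\le 2c-N$. By Lemma~\ref{lem:nu}, the distance from $[x', y']$ to $w$ tends to zero as $N\to\infty$.

So $[\cdot, \cdot]$ is a direct product structure on $\M$ whose plaques are the leaves. By~\eqref{eq:local}, it agrees locally with the product structure of $\X$. By~\eqref{eq:oneplaque}, applied to the iterates of a pair of points, the topology induced on a leaf from $\M$ is the intrinsic one. Hence $\pi$ is a splitting.
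\end{proof}

\subsection{Two polynomial estimates}
In this subsection and the next one we assume condition (2) of Theorem~\ref{th:main}.

\begin{lemma}
\label{lem:count}
There is $C>0$ with the following property. If $x_0, \ldots, x_N$ lie in a ball of radius $R\ge 2$ and $\sigma_+(x_{i-1}, x_i)\le 0$ for all $i$, then $\sigma_+(x_0, x_N)\le C\log R$. The same holds for $\sigma_-$.
\end{lemma}

\begin{proof}
The group $G$ has polynomial growth, so the ball is covered by at most $R^{D}$ sets of diameter at most $\delta$, where $D$ is a constant. Pass to a shortest subsequence that has the same endpoints and satisfies the same hypothesis. By~\eqref{eq:oneplaque}, two of its points that lie in one set of the covering must be consecutive. So it has at most $2R^D$ points, and~\eqref{eq:chain} applies.
\end{proof}

We do not know yet that $\phi$ is hyperbolic. The next lemma holds without this.

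\begin{lemma}
\label{lem:polynomial}
For every $k$ there is a polynomial $p$ with the following property. If $(x_j)$ and $(y_j)$ are $k$-pseudo-orbits, $n\ge 1$, and $d(x_j, y_j)\le k$ for $j=\pm n$, then $d(x_j, y_j)\le p(n)$ for all $|j|\le n$.
\end{lemma}

\begin{proof}
Let $Q$ be a characteristic torsion-free nilpotent subgroup of finite index in $G$, and fix $o\in\M$. Approximate $x_j$ and $y_j$, with bounded error, by points $g_jo$ and $g_j'o$, where $g_j, g_j'\in Q$. The elements $e_j=g_j^{-1}g_j'$ satisfy
\[e_{j+1}=a_j\phi(e_j)b_j,\]
and the lengths of $a_j$, $b_j$ and $e_{\pm n}$ are bounded in terms of $k$. We show that these conditions imply a polynomial bound on $|e_j|$ for $|j|\le n$, by induction on the nilpotency class of $Q$.

Let $Z\cong\Z^d$ be the center of $Q$. The group $Q/Z$ is torsion-free and has smaller class. So we can write $e_j=c_jz_j$, where $z_j\in Z$ and $|c_j|$ is polynomially bounded in $n$. Then the elements
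\[z_{\pm n}\quad\text{and}\quad z_{j+1}\phi(z_j)^{-1}=c_{j+1}^{-1}a_j\phi(c_j)b_j\]
have polynomially bounded length in $Q$. Subgroups of finitely generated nilpotent groups are at most polynomially distorted, so these elements also have polynomially bounded norm in $Z\otimes\R$.

Write $Z\otimes\R=E\oplus E'$, where $E$ and $E'$ correspond to the eigenvalues of $\phi$ of absolute value at most $1$ and greater than $1$. The norms of $\phi^i|_E$ and $\phi^{-i}|_{E'}$ grow at most polynomially in $i\ge 0$. Solving the recursion for $z_j$ forward from $-n$ on $E$, and backward from $n$ on $E'$, we get a polynomial bound on $z_j$.
\end{proof}

\subsection{Construction of the splitting}
We extend holonomies along paths, as is done in~\cite{brinmanning} and~\cite[Section~7]{nek} under pinching conditions. Here the two lemmas above replace pinching. For invariant subsets of tori, related rigidity results are due to R.~Ma\~n\'e~\cite{mane}.

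\begin{proposition}
\label{pr:complete}
If $y\in W_+(x)$ and $z\in W_-(x)$, then $W_-(y)\cap W_+(z)\ne\emptyset$.
\end{proposition}

\begin{proof}
Choose a path from $x$ to $y$ in $W_+(x)$ and a path from $x$ to $z$ in $W_-(x)$. Let $k\ge\max\{2, \epsilon\}$ be an upper bound for the diameter of their union. Let $p$ be the polynomial of Lemma~\ref{lem:polynomial}. Choose an integer $n_0\ge\max\{1, C\log k\}$ such that
\begin{equation}
\label{eq:n0}
C\log(p(n)+k)<n\qquad\text{for all }n>n_0,
\end{equation}
and put $N=n_0+2c+\Delta$. Choose points $x=y_0, \ldots, y_I=y$ and $x=z_0, \ldots, z_J=z$ on the two paths, so that
\[\sigma_+(y_i, y_{i+1})\le-N,\qquad\sigma_-(z_j, z_{j+1})\le-N.\]

Denote by $w_{i, j}$ the point of $W_-(y_i)\cap W_+(z_j)$, if there is one. We have $w_{i, 0}=y_i$ and $w_{0, j}=z_j$. We prove by induction on $i$ that the points $w_{i, j}$ exist for all $j$, and that
\begin{align}
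\sigma_+(w_{i-1, j}, w_{i, j})&\le 0, & \sigma_-(w_{i, j-1}, w_{i, j})&\le 0,\label{eq:steps}\\
\sigma_+(z_j, w_{i, j})&\le n_0, & \sigma_-(y_i, w_{i, j})&\le n_0,\label{eq:sides}
\end{align}
whenever the indices make sense. For $i=0$ this follows from Lemma~\ref{lem:count}.

Assume the statement for all indices up to $i<I$. Lemma~\ref{lem:corner}, applied to $y_i$, $y_{i+1}$ and $w_{i, j}$, shows that $w_{i+1, j}$ exists and that
\[\sigma_+(w_{i, j}, w_{i+1, j})\le c-N\le 0,\qquad\sigma_-(y_{i+1}, w_{i+1, j})\le n_0+c.\]
By~\eqref{eq:chain}, also $\sigma_+(z_j, w_{i+1, j})\le n_0+\Delta$. Let $n$ be the least integer $n\ge n_0$ such that
\[\sigma_+(z_j, w_{i', j})\le n,\qquad\sigma_-(y_{i'}, w_{i', j})\le n\qquad\text{for all }i'\le i+1\text{ and all }j.\]
We have shown that $n\le N-c$. So Lemma~\ref{lem:corner} applies to $z_j$, $w_{i+1, j}$ and $z_{j+1}$, and gives $\sigma_-(w_{i+1, j}, w_{i+1, j+1})\le c-N\le 0$. This proves~\eqref{eq:steps} for $i+1$.

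It remains to show that $n=n_0$. Let $i'\le i+1$. Consider the $k$-pseudo-orbit that follows the orbit of $y_{i'}$ at negative times and the orbit of $z_j$ at non-negative times. At the times $\pm n$ it is within $\epsilon$ of the orbit of $w_{i', j}$. By Lemma~\ref{lem:polynomial}, $d(z_j, w_{i', j})\le p(n)$. So all the points $w_{i', j}$ lie in the ball of radius $p(n)+k$ around $x$. By~\eqref{eq:steps}, Lemma~\ref{lem:count} applies to the rows and columns of this array. It bounds $\sigma_+(z_j, w_{i', j})$ and $\sigma_-(y_{i'}, w_{i', j})$ by $C\log(p(n)+k)$. In view of~\eqref{eq:n0} and the minimality of $n$, we get $n=n_0$. This proves~\eqref{eq:sides} for $i+1$.

The point $w_{I, J}$ belongs to $W_-(y)\cap W_+(z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
The implication (1)$\Rightarrow$(2) was proved in Section~\ref{s:shadowing}.

Assume (2). Write $x\approx y$ if $W_+(x)$ meets $W_-(y)$. This relation is symmetric, by Proposition~\ref{pr:complete} applied at the point of intersection. It is also transitive. Indeed, if $v\in W_+(x)\cap W_-(y)$ and $v'\in W_+(y)\cap W_-(z)$, then the same proposition, applied at $y$, shows that $W_+(v)=W_+(x)$ meets $W_-(v')=W_-(z)$. By~\eqref{eq:local}, the equivalence classes are open. Since $\M$ is connected, there is only one class.

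So $\pi$ is a splitting, by Proposition~\ref{pr:splitting}. By Theorem~\ref{th:nek}, $(\X, f)$ is conjugate to a hyperbolic automorphism of an infra-nilmanifold $\Gamma\backslash L$. The universal covering $L\arr\Gamma\backslash L$ is a splitting, and any two splittings of a connected and locally connected Smale space are isomorphic as coverings~\cite[Proposition~5.3]{nek}. This proves (3).

The implication (3)$\Rightarrow$(1) is classical, compare~\cite{franks}; we recall the argument. We may assume that $\M=L$, that $F$ is a hyperbolic automorphism of $L$, and that $d$ is a left-invariant Riemannian metric. If $x$ and $y$ have parallel orbits, then $x^{-1}y$ has a bounded orbit. Passing to the Lie algebra, we get $x=y$.

If $L$ is abelian, the shadow of a pseudo-orbit is found by summing geometric series in the stable and unstable directions. In general, let $Z$ be the center of $L$. By induction on the nilpotency class, applied to $L/Z$, a pseudo-orbit is parallel to a sequence $(z_nF^ny)$ with $z_n\in Z$. Then $(z_n)$ is a pseudo-orbit in $Z$, so it is parallel to the orbit of some $z\in Z$. The original pseudo-orbit is parallel to the orbit of $zy$. \qed

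\begin{remark}
Virtual nilpotency of $G$ was obtained from global shadowing only through Propositions~\ref{pr:entropy} and~\ref{pr:growth}. To remove the hypothesis on the group from Theorem~\ref{th:nek} altogether, it would be enough to prove finite entropy, and a uniform exponential lower bound for $\lambda^*$, for an arbitrary splitting. Our proofs of both statements use pseudo-orbits with arbitrarily many jumps, and we do not know how to avoid this.
\end{remark}

\end{document}
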